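\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}[thmIntro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathbb{M}}
\newcommand{\ov}[1]{\overline{#1}}

\title{Equations in Burnside groups are stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in a free Burnside group of large odd exponent every quantifier-free formula is stable, and every system of equations of bounded length is equivalent to a subsystem of bounded size. The exponent does not depend on the equations.
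\end{abstract}

\section{Introduction}

The solution of Tarski's problem \cite{Sel6,KM} led Sela to the discovery that free groups, and more generally torsion-free hyperbolic groups, are stable \cite{Sel8}. These are stable groups of a new kind: they are far from solvable, and yet they do not come from a field. For free groups this was made precise in \cite{BS}.

\begin{theorem}[Byron--Sklinos]
Every field definable in a non abelian free group is finite.
\end{theorem}

One would like to know how far from an algebraic group a stable group can be, and finite exponent is a natural test. A linear group of finite exponent is locally finite, and an infinite superstable group has an infinite abelian subgroup \cite{Che,BL}. As far as we know, it is open whether a stable group of finite exponent must be locally finite, and whether an infinite one must have an infinite abelian subgroup. The obvious candidates for counterexamples are the free Burnside groups $F_r/F_r^n$ with $r\geq 2$ and $n$ large and odd. They are infinite and their abelian subgroups are cyclic \cite{Adi}.

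Here the difficulty begins with a single equation. In a free group, equations are stable because the group is linear. A Burnside group is not linear, and it has no action on a hyperbolic space with a loxodromic element. Coulon and Sela \cite{CSe} began the study of the first-order theory of these groups, and proved among other things the following.

\begin{theorem}[Coulon--Sela]
Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group, and let $G$ be a finitely generated group no quotient of which has an essential root splitting. If $n$ is odd and large enough in terms of $\Gamma$ and $G$, then every morphism $G\to\Gamma/\Gamma^n$ with non abelian image lifts to $\Gamma$.
\end{theorem}

Their results are asymptotic: the equations are chosen first and the exponent afterwards. To study the theory of one Burnside group, we have to fix $n$ and allow equations much longer than $n$. Such equations can involve the law $x^n=1$ at many scales at once. Our main result covers all of them.

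\begin{thmIntro}\label{Main}
Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group. There is $n_0$ such that for every odd $n\geq n_0$ the group $B=\Gamma/\Gamma^n$ has the following properties.
\begin{enumerate}
\item For all $m$ and $\ell$ there is $N$ such that every system of equations in $m$ unknowns with coefficients in $B$, each equation having at most $\ell$ occurrences of unknowns, is equivalent in $B$ to a subsystem of at most $N$ equations.
\item Every quantifier-free formula is stable in $B$.
\end{enumerate}
\end{thmIntro}

Some condition on the exponent is needed. For large $n$ divisible by $2^9$, free Burnside groups contain arbitrarily long direct products of non abelian dihedral groups \cite{IO}, so $xy=yx$ is unstable.

The central construction of \cite{BS} is the twin tower, in which two generic points of a definable set lie in two copies of a group amalgamated over a common subgroup. We deduce Theorem \ref{Main} from the existence of such twins in the variety of exponent $n$.

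\begin{thmIntro}\label{Twin}
Let $B$ be as in Theorem \ref{Main}, and let $(a_i)_{i\in\mathbb Q}$ be an indiscernible sequence of finite tuples in a sufficiently saturated elementary extension of $B$. Then there are subgroups $B_0\supseteq a_0$ and $B_1\supseteq a_1$, a common subgroup $C$, and an isomorphism $B_1\to B_0$ fixing $C$ and sending $a_1$ to $a_0$, such that the natural map
\[
(B_0*_CB_1)/(B_0*_CB_1)^n\longrightarrow\langle B_0,B_1\rangle
\]
is an isomorphism.
\end{thmIntro}

\begin{corIntro}\label{Cor}
\begin{enumerate}
\item For every large prime $p$ there is an infinite two-generated group of exponent $p$ in which all quantifier-free formulas are stable and all abelian subgroups have order at most $p$.
\item If $B$ is as in Theorem \ref{Main}, no infinite subset of $B^m$ carries a field structure whose subtraction, multiplication and inversion are given by words with coefficients.
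\end{enumerate}
\end{corIntro}

We do not prove that the full first-order theory of $B$ is stable. Nor do we prove that $B$ is equationally noetherian, which would amount to finding finite equivalent subsystems without the bound $\ell$. Both problems remain open.

The proof uses the approximation of $B$ by hyperbolic groups due to Delzant and Gromov \cite{DG}, in the form developed by Coulon \cite{Cou14}. We view a shortest unexplained relation between $B_0$ and $B_1$ as a polygon. As in the work of Coulon and Steenbock \cite{CSt}, we examine it at the stages of the approximation where its sides have moderate length. If the polygon runs around almost all of a relator $u^n$, we show that either its sides overlap in a forbidden way, or a conjugate of $u$ is a short word in $B_0$ and $B_1$. In the second case the law itself shortens the polygon. So the polygon closes up at earlier and earlier stages, until hyperbolicity forces a forbidden overlap. The way we carry overlaps from one stage to the previous one is modelled on Coulon's lifting of powers \cite{Cou18}. We use neither real trees nor the shortening argument.

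Section \ref{Stab} gives the model theoretic background. Section \ref{Hyp} recalls the approximating actions and compares consecutive ones. Section \ref{Lifts} is about lifting elements of $B$ to $\Gamma$. In Section \ref{Poly} we turn a minimal counterexample into a polygon and study its overlaps. Section \ref{Proof} contains the main proof, which has two cases according to whether or not a single side carries a long part of a relator.

\section{Some local stability}\label{Stab}

\begin{definition}
A formula $\phi(x,y)$ is \emph{equational} in a structure if there is $N$ for which there are no tuples $b_1,c_1,\ldots,b_N,c_N$ with $\phi(c_j,b_i)$ for all $i<j$ and $\neg\phi(c_i,b_i)$ for all $i$.
\end{definition}

Every conjunction of instances $\phi(x,b)$ is then equivalent to the conjunction of at most $N$ of them. Equational formulas are stable \cite{PS}, and stable formulas are closed under Boolean combinations.

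For the rest of this section $\M$ is a monster model of a theory with definable Skolem functions, one of whose sorts is a group $B^*$ of exponent $n$. Definably closed sets are then elementary substructures, so they are algebraically closed. We fix an indiscernible sequence $(a_i)_{i\in\mathbb Q}$ in $\M$.

\begin{definition}
A \emph{base} is a small set $P$ over which $(a_i)$ is indiscernible. The elements of $\dcl(P)$, $\dcl(Pa_0)$ and $\dcl(Pa_1)$ are called \emph{constant}, \emph{left} and \emph{right} respectively. If $z=f(a_0)$ or $z=f(a_1)$ with $f$ definable over $P$, we put $z^{(i)}=f(a_i)$. The base is \emph{full} if every formula over $Pa_0$ satisfied by $a_1$ is satisfied by a tuple from $P$.
\end{definition}

Over a full base, an element that is both left and right is constant.

\begin{lemma}\label{Bases}
Let $P$ be a base.
\begin{enumerate}
\item If $(a_i)$ is prolonged at one end to a longer $P$-indiscernible sequence, then $P$ together with the new terms is a base.
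\item $P$ is contained in a full base.
\item Let $\Phi$ be a partial type over $P$. If some $p$ satisfies $\Phi(p,a_i,a_j)$ for all $i<j$, then there is such a $p$ for which $Pp$ is a base.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point is clear. For the second, prolong the sequence on the right by an infinite set of indices with no least element. For the third, Ramsey's theorem and compactness give a $Pp$-indiscernible sequence that satisfies the same conditions and has the same type over $P$. Move it to $(a_i)$ by an automorphism fixing $P$.
\end{proof}

\begin{definition}
Let $C$, $B_0$, $B_1$ be the groups of constant, left and right elements of $B^*$. Put $H_P=B_0*_CB_1$ and let $\pi:H_P\to B^*$ be the natural morphism. The \emph{length} $|w|$ of $w\in H_P$ is the least number of factors from $B_0\cup B_1$ with product $w$.

We call $w\in H_P$ \emph{formal} if every base containing $P$ lies in a base $Q$ such that the image of $w$ in $H_Q$ belongs to $H_Q^n$.
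\end{definition}

The formal elements form a normal subgroup lying between $H_P^n$ and $\ker\pi$. Our aim is to show that for Burnside groups it is all of $\ker\pi$.

\section{Actions on hyperbolic spaces}\label{Hyp}

\subsection{The approximating sequence}

Fix a non-cyclic torsion-free hyperbolic group $\Gamma$. We write $O(1)$ for a quantity bounded in terms of $\Gamma$ alone, and in particular independently of the exponent $n$ and the level $k$ below. \emph{Close} means at distance $O(1)$. The stable translation length of an isometry $u$ is $\|u\|$.

\begin{fact}[Delzant--Gromov, Coulon]\label{Approx}
There are $\delta>0$, $\rho\geq10^4\delta$, $\lambda\in(0,10^{-3}]$ and $\tau\in(0,1]$ such that the following holds for all large odd $n$. There are normal subgroups $1=N_0\leq N_1\leq\cdots$ of $\Gamma$ with union $\Gamma^n$, and proper cocompact actions of $G_k=\Gamma/N_k$ on proper geodesic $\delta$-hyperbolic spaces $(X_k,d_k)$, such that:
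\begin{enumerate}
\item Elementary subgroups of $G_k$ are cyclic, finite ones have order at most $n$, and $\|u\|\geq\tau$ for every loxodromic $u$.
\item For each $r$ there is $\kappa(r)$, independent of $n$ and $k$, such that the elements moving each of two given points at distance at least $\kappa(r)$ by at most $r$ generate an elementary subgroup.
\item The group $N_{k+1}/N_k$ is generated by the $n$-th powers of the \emph{roots of level $k$}. These are primitive loxodromic elements $u\in G_k$ with $\|u\|=O(1)$, and they form a set closed under conjugation and inversion. Each root has an invariant cylinder $Y_u$ at Hausdorff distance $O(1)$ from a geodesic $A_u$ joining its fixed points at infinity. Distinct cylinders project on each other with diameter $O(1)$.
\item Let $(\dot X_k,\dot d)$ be obtained by rescaling $X_k$ by $\lambda$ and attaching a hyperbolic cone of radius $\rho$, with apex $v_u$, along each $Y_u$. Then $\dot X_k$ is $\delta$-hyperbolic, and $X_{k+1}$ is its quotient by $N_{k+1}/N_k$.
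\item If $g\in N_{k+1}\setminus N_k$ and $x\in X_k$, then for some root $u$ the projections of $x$ and $gx$ on $A_u$ are at distance at least $n\|u\|-O(1)$.
\end{enumerate}
\end{fact}

For (1)--(4) see \cite[Proposition 7.1]{Cou14} and \cite[Theorem 9.4 and Proposition 10.1]{CSt}; point (2) uses the Margulis lemma of \cite[Section 2]{CSt}. These statements fix an auxiliary integer $n_1$, which determines $\lambda$ and $\tau$, and then apply to every odd $n\geq n_1$. This is why the constants do not depend on $n$. Point (5) is the Greendlinger lemma \cite[Theorem 3.4]{Cou18}, applied after a rescaling independent of $n$.

By (1) and (2), the number of elements described in (2) is bounded in terms of $r$ and $n$. We refer to this as \emph{acylindricity}.

We also use the basic properties of the cone-off, for which see \cite{Cou14}. An apex is at distance $\rho$ from $X_k$. Points $x,y\in X_k$ with $\dot d(x,y)<2\rho$ satisfy $d_k(x,y)=O(1)$. The distance between points of $X_k$ is the infimum of the lengths of paths made of segments in $X_k$ and passages through cones, where a passage either is shorter than $2\rho$ or has length $2\rho$ and goes through the apex. By a \emph{geodesic of $\dot X_k$} we mean such a path whose length is within $\delta$ of the infimum. It follows that:

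\begin{itemize}
\item[$(*)$] A geodesic of $\dot X_k$ of length $r$ can be cut at points of $X_k$ into $O(1)(r+1)$ parts, each of which is a passage through an apex or has endpoints close in $X_k$.
\end{itemize}

The next fact holds whenever uniformly quasiconvex subsets of a hyperbolic space are coned off \cite[Section 2]{KR}; see also \cite[Section 2]{Cou18}.

\begin{fact}[Kapovich--Rafi]\label{KR}
In $\dot X_k$, a geodesic of $X_k$ is at Hausdorff distance $O(1)$ from any geodesic of $\dot X_k$ with the same endpoints.
\end{fact}

The group $\Gamma$ acts on every $X_k$, and the natural maps $X_k\to X_{k+1}$ are equivariant and $\lambda$-Lipschitz. Fix a point $o\in X_0$ and identify $g\in\Gamma$ with the image of $go$ in each $X_k$. This gives meaning to $d_k(g,h)$, to $|g|_k=d_k(1,g)$, and to a geodesic $[g,h]_k$. If $\Gamma$ is $r$-dense in $X_k$, then it is $(\lambda r+\rho)$-dense in $X_{k+1}$. So it is $O(1)$-dense at every level. We put $B=\Gamma/\Gamma^n$ and write $\bar g$ for the image in $B$ of an element of $\Gamma$ or $G_k$.

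\subsection{Heights and overlaps}

For a root $u$ put $T_u=n\|u\|$. Choose a \emph{height} $h_u:X_k\to\mathbb R$ that is within $O(1)$ of the coordinate of the projection on $A_u$ and satisfies $h_u(ux)=h_u(x)+\|u\|$. One is obtained by averaging that coordinate with an invariant mean on $\langle u\rangle$. The \emph{rise} of a pair is
\[
\angle_u(x,y)=h_u(y)-h_u(x).
\]
We make these choices so that rises are $G_k$-equivariant and $\angle_{u^{-1}}=-\angle_u$.

If $\angle_u(x,y)$ exceeds a certain $O(1)$, then $[x,y]_k$ runs along $A_u$ between the two projections. Hence in that case
\begin{equation}\label{Turn}
d_k(x,u^{-n}y)\leq d_k(x,y)-\angle_u(x,y)+|\angle_u(x,y)-T_u|+O(1).
\end{equation}

The \emph{signed overlap} of two pairs is
\[
\langle x,y;x',y'\rangle_k=\tfrac12\big(d_k(x,y')+d_k(y,x')-d_k(x,x')-d_k(y,y')\big),
\]
and their \emph{overlap} is its absolute value. Up to $O(1)$, the overlap is the length along which $[x,y]_k$ and $[x',y']_k$ fellow travel. The signed overlap is exactly additive under concatenation in each of the two pairs, and $\langle x,y;x,y\rangle_k=d_k(x,y)$. If the intervals of $u$-heights spanned by two pairs share a subinterval of length $r$, then their overlap is at least $r-O(1)$.

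\medskip\noindent
\textbf{Convention.} Fix $R\geq1$ much larger than the finitely many $O(1)$ terms in this paper and their images under $\kappa$. None of these depends on $R$. Put
\[
\eps=\frac{\tau}{2000R},
\]
and fix an odd $n\geq10^8(R/\tau)^2$ to which Fact \ref{Approx} applies. Then $\eps T_u\geq10^4R$ for every root $u$. From now on \emph{bounded} allows dependence on $n$, but not on the level.

\begin{definition}
A pair $(x,y)$ is \emph{$\theta$-reduced at level $k$} if $|\angle_u(x,y)|\leq\theta T_u$ for every root $u$ of level $k$. It is \emph{reduced} if it is $(1-\eps)$-reduced. These terms apply to $g\in\Gamma$ through the pair $(1,g)$.
\end{definition}

\subsection{Passing between levels}

We say that $v_u$ is \emph{between} $x$ and $y$ if $\dot d(x,y)=\dot d(x,v_u)+\dot d(v_u,y)$.

\begin{lemma}\label{Apex}
Let $u$ be a root of level $k$ and let $x,y\in X_k$.
\begin{enumerate}
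\item If $v_u$ is not between $x$ and $y$, then $\angle_u(x,y)=O(1)$.
\item Suppose $p,q\in X_k$ are within $100\delta$, in $\dot X_k$, of two points occurring in this order on a geodesic of $\dot X_k$ from $x$ to $y$. If $|\angle_u(p,q)|\geq R$, then $\angle_u(x,p)=O(1)$ and $\angle_u(q,y)=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a geodesic of $\dot X_k$ from $x$ to $y$ that misses $v_u$. By Fact \ref{KR} there is $D=O(1)$ with the following property: if a subpath with endpoints in $X_k$ avoids the ball of radius $D$ about $v_u$, then the corresponding geodesic of $X_k$ does not run along $A_u$, so the rise is $O(1)$. Removing two such subpaths leaves a path of length $O(1)$. Cut it as in $(*)$. Each part has close endpoints or has both endpoints on a cylinder other than $Y_u$. So each part has rise $O(1)$.

(2) By (1), $v_u$ is between $p$ and $q$. Therefore
\[
\dot d(x,v_u)\geq\dot d(x,q)-\dot d(v_u,q)\geq\dot d(x,p)+\dot d(p,v_u)-500\delta>\dot d(x,p).
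\]
So $v_u$ is not between $x$ and $p$, and (1) applies. The other end is symmetric.
\end{proof}

\begin{lemma}\label{Up}
Let $(x,y)$ be reduced at level $k$. Then $d_{k+1}(x,y)=\dot d(x,y)$, and the image of $[x,y]_k$ is at Hausdorff distance $O(1)$ from $[x,y]_{k+1}$. Moreover $d_k(x,y)$ is bounded in terms of $d_{k+1}(x,y)$.
\end{lemma}

\begin{proof}
Let $g\in N_{k+1}\setminus N_k$. The Greendlinger lemma gives a root $u$ with $\angle_u(y,gy)\geq T_u-O(1)$. Then $\angle_u(x,gy)\geq R$, so $v_u$ is between $x$ and $gy$. As $u$ fixes $v_u$, we get $\dot d(x,u^{-n}gy)\leq\dot d(x,gy)$. By \eqref{Turn}, replacing $g$ with $u^{-n}g$ decreases $d_k(y,gy)$ by at least $1$. After finitely many steps $g\in N_k$. This shows that $\dot d(x,y)\leq\dot d(x,gy)$ for all $g\in N_{k+1}$, which is the first assertion. The second follows from Fact \ref{KR}.

For the last, cut a geodesic of $\dot X_k$ as in $(*)$. By Lemma \ref{Apex}(2), the endpoints of a passage through $v_u$ are at distance at most $T_u+O(1)$ in $X_k$.
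\end{proof}

\begin{corollary}\label{Persist}
Let $(x,y)$ be reduced at all levels $\geq k$, and let $p,q$ be close to $[x,y]_k$. Then $p,q$ are close to $[x,y]_j$ for all $j\geq k$, uniformly in $j$. In particular $|\angle_u(p,q)|\leq|\angle_u(x,y)|+O(1)$ for every root $u$ of level at least $k$.
\end{corollary}

\begin{proof}
The distance $r_j$ from $p$ to $[x,y]_j$ satisfies $r_{j+1}\leq\lambda r_j+O(1)$.
\end{proof}

Next we carry an overlap one level down. It becomes much longer, unless the two geodesics go around a relator in opposite directions. In that case a small rotation about the relator produces a long overlap.

\begin{lemma}\label{Down}
Let $(x,y)$ and $(x',y')$ be reduced at level $k$, with overlap at least $R$ at level $k+1$. Then there are $c\in N_{k+1}$ and $t\in\Gamma$ such that $(x,y)$ and $(ctx',cty')$ have overlap at least $100R$ at level $k$. Here either $t=1$, or $t$ represents a power of a root $u$ of level $k$ with $\|t\|\leq200R$ and $|\angle_u(x',y')|\geq1000R$.
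\end{lemma}

\begin{proof}
We may assume that the signed overlap is positive. Let $\sigma,\sigma'$ be geodesics of $\dot X_k$ joining the two pairs. By Lemma \ref{Up} their images in $X_{k+1}$ are within $\delta$ of being shortest. So there are points $p,q\in\sigma\cap X_k$, in this order and at distance at least $R-O(1)$, whose images are within $50\delta$ of the images of two points $p',q'$ occurring in this order on $\sigma'$. Translating $\sigma'$ by an element of $N_{k+1}$, which accounts for $c$, we may assume $\dot d(p,p')\leq100\delta$. Choose $g\in N_{k+1}$ with $\dot d(gq,q')\leq100\delta$.

Suppose first that $g\in N_k$. Consider the two points of $\sigma$ between $p$ and $q$ at distance $R/4$ from $p$ and from $q$. They are at distance at least $R/4-O(1)$ from the geodesics of $\dot X_k$ joining $x$ to $x'$ and $y$ to $y'$. By Fact \ref{KR} they are close in $\dot X_k$ to points $a,b\in[x,y]_k$, and $a,b$ are close neither to $[x,x']_k$ nor to $[y,y']_k$. Quadrilaterals are thin, so $a,b$ are close to $[x',y']_k$. Since $d_k(a,b)\geq(R/2-O(1))/\lambda\geq200R$, we can take $t=1$.

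Otherwise there is a root $u$ with $\angle_u(gq,q)\geq T_u-O(1)$. Put $\alpha=\angle_u(p,q)$ and $\beta=\angle_u(gq,p)$. Apply Lemma \ref{Apex}(2) to $p,q$ on $\sigma$ and to $p,gq$ near $\sigma'$. It shows that $\alpha,\beta\leq(1-\eps)T_u+O(1)$, and hence that $\alpha,\beta\geq\eps T_u-O(1)$. Normalize $h_u(p)=0$. By the same lemma, $(x,y)$ spans the heights $[0,\alpha]$ and $(x',y')$ spans $[-\beta,0]$, up to $O(1)$. Take $t=u^j$ with $150R\leq j\|u\|\leq200R$.
\end{proof}

\section{Reduced lifts}\label{Lifts}

\begin{definition}
The \emph{scale} of $g\in\Gamma$ is $\nu(g)=\min\{k:|g|_k\leq1\}$. The scale $\nu(b)$ of $b\in B$ is the least scale of a lift of $b$.
\end{definition}

Clearly $\nu(b^{-1})=\nu(b)$ and $\nu(bb')\leq\max\{\nu(b),\nu(b')\}+1$. By properness, only finitely many elements of $B$ have a given scale.

\begin{lemma}\label{Lift}
\begin{enumerate}
\item Every $b\in B$ has a lift $g$ with $\nu(g)=\nu(b)$ that is $0.51$-reduced at all levels.
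\item If $\bar g=1$ and $|g|_k\leq1$, then $g\in N_k$.
\item The number of roots $u$ of level $k$ with $|\angle_u(1,g)|\geq R$ is bounded in terms of $|g|_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start with a lift $g$ of scale $\nu(b)$. For $k=\nu(b)-1,\ldots,0$ in turn, replace $g$ by an element of $N_{k+1}g$ that minimizes $|\cdot|_k$. This changes nothing at levels above $k$. By \eqref{Turn}, the result is $0.51$-reduced at level $k$.

(2) Otherwise $g\in N_{j+1}\setminus N_j$ for some $j\geq k$, and the Greendlinger lemma contradicts $|g|_j\leq1$.

(3) Mark the points of $[1,g]_k$ at integer distance from $1$. Such a root moves two marked points at distance at least $R/2$ by $O(1)$. Apply acylindricity.
\end{proof}

A lift as in (1) will be called \emph{standard}. By Lemma \ref{Up}, its length at level $k$ is bounded in terms of $\nu(b)-k$.

\begin{lemma}\label{Few}
Let $b\in B$. The lifts $g$ of $b$ that satisfy $|g|_k\leq E$ and are $0.9$-reduced at all levels $\geq k$ represent a number of elements of $G_k$ that is bounded in terms of $E$.
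\end{lemma}

\begin{proof}
By Lemma \ref{Lift}(2), all these lifts agree in $G_{k+s}$ as soon as $2E\lambda^s\leq1$. So fix one of them, $g$, and a level $j\geq k$. It suffices to bound the number of classes in $G_j$ of those lifts $g'$ that agree with $g$ in $G_{j+1}$.

If $g\neq g'$ in $G_j$, there is a root $u$ of level $j$ with $\angle_u(g,g')\geq T_u-O(1)$. Since $g'$ is $0.9$-reduced, $|\angle_u(1,g)|\geq R$. Replace $g$ by $u^ng$ and repeat. By \eqref{Turn} each step decreases $d_j(g,g')$ by at least $1$. So we reach $g'$ in at most $2E$ steps, through elements of length at most $3E$. By Lemma \ref{Lift}(3) there are boundedly many choices at each step.
\end{proof}

\begin{lemma}\label{Mal}
There is an integer $m$ with the following property. If $p,q\in B$ and there are $m$ distinct elements $b$ with $\nu(b)\leq k$ and $\nu(pbq)\leq k$, then $\nu(p)\leq k+m$ and $\nu(q)\leq k+m$.
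\end{lemma}

\begin{proof}
Choose $s$ with $\lambda^{1-s}\geq R$, and suppose that $j=\nu(p)-s$ exceeds $k$. A standard lift $g$ of $p$ has $|g|_j\geq R$, and $|g|_j$ is bounded. Fix one of the elements $b$, say $b_0$. For each $b$, both $bb_0^{-1}$ and
\[
pbb_0^{-1}p^{-1}=(pbq)(pb_0q)^{-1}
\]
have scale at most $j$. Let $c$ and $c'$ be their standard lifts. Then $c'gc^{-1}$ is a lift of $p$ of bounded length at level $j$, and it is $0.9$-reduced at all levels $\geq j$. By Lemma \ref{Few} it takes boundedly many values in $G_j$.

If $b_1$ and $b_2$ give the same value, then $c_1'^{-1}c_2'=gc_1^{-1}c_2g^{-1}$ in $G_j$. This element moves both $1$ and $g$ by at most $2$. So acylindricity bounds the number of elements $b$. If $m$ exceeds this bound, we conclude that $\nu(p)\leq k+s$. Finally $q=b^{-1}p^{-1}(pbq)$ has scale at most $k+s+2$.
\end{proof}

\section{Polygons}\label{Poly}

Consider the structure with sorts $\Gamma$, $B$, $\mathbb N$, $\mathbb R$ and $\bigsqcup_kX_k$, and with a symbol for every relation and function on these sorts. From now on $\M$ is a monster model of its theory. We write $\Gamma^*$ and $B^*$ for its first two sorts. The results of Sections \ref{Hyp} and \ref{Lifts} hold in $\M$ with the same constants, at all levels, including nonstandard ones.

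A number is \emph{finite} if it is bounded by an ordinary integer. For levels, $k\preceq k'$ means that $k\leq k'+s$ for some finite $s$, and $k\sim k'$ means $k\preceq k'\preceq k$. Sets that were of bounded size are now finite. So if such a subset of $G_k$ is defined with left (right, constant) parameters, each of its elements has a left (right, constant) representative in $\Gamma^*$.

\subsection{A minimal counterexample}

Fix an indiscernible sequence $(a_i)$ in $\M$, and suppose that over some base there is an element of $\ker\pi$ that is not formal. Then there are a base $P$ and $w\in\ker\pi\leq H_P$ such that $w\notin H_Q^n$ for every base $Q\supseteq P$. Choose such a pair with $|w|$ minimal. We may enlarge $P$ and conjugate $w$ freely, and we have:

\begin{itemize}
\item[$(\dagger)$] Every element of $\ker\pi$ shorter than $w$ is formal, and $w$ is not.
\end{itemize}

Over a full base $B_0\cap B_1=C$, so $|w|>2$. Thus $w$ is an alternating product of $2\ell$ left and right factors, with $\ell\geq2$. By minimality no factor $b$ becomes constant over a larger base. Hence the $b^{(i)}$ are pairwise distinct.

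We first multiply each factor by constants so as to make its scale as small as possible. Let $m$ be as in Lemma \ref{Mal}.

\begin{lemma}\label{Optimal}
Let $b\in B^*$ be left or right, with the $b^{(i)}$ pairwise distinct. After enlarging the base, there are constants $p,q\in B^*$ such that for all $p',q'\in B^*$ and every set $S$ of $m+1$ indices,
\[
\max_{i\in S}\nu(pb^{(i)}q)\preceq\max_{i\in S}\nu(p'b^{(i)}q').
\]
\end{lemma}

\begin{proof}
Let $\sigma(S)$ be the minimum of the right hand side over all $p',q'$. Let $(p_S,q_S)$ be a minimizing pair, definable from the $b^{(i)}$ with $i\in S$. If $|S\cap S'|=m$, then Lemma \ref{Mal} shows that $p_Sp_{S'}^{-1}$ and $q_{S'}^{-1}q_S$ have scale $\preceq\max\{\sigma(S),\sigma(S')\}$.

By indiscernibility, either $\sigma(\{i_0,\ldots,i_m\})\leq\sigma(\{i_1,\ldots,i_{m+1}\})$ for all $i_0<\cdots<i_{m+1}$, or the reverse inequality always holds. Assume the former; the other case is symmetric. Prolong the sequence on the left by a set $S_0$ of $m+1$ indices, add the new terms to the base, and take $(p,q)=(p_{S_0},q_{S_0})$.

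Given $S$, slide a window of $m+1$ consecutive indices along $S_0\cup S$. The value of $\sigma$ does not decrease along the way. So $pp_S^{-1}$ and $q_S^{-1}q$ have scale $\preceq\sigma(S)$, and the lemma follows.
\end{proof}

Next we remove the initial and final segments that the $b^{(i)}$ have in common.

\begin{proposition}\label{Normal}
After passing to a larger full base and conjugating $w$, we can write $w=\bar z_1\cdots\bar z_{4\ell}$, where the $z_r\in\Gamma^*$ are in turn left, constant, right, constant, and so on. This can be done so that for some infinite level $k^*$ the following hold. We call the levels $k\sim k^*$ \emph{top levels}.
\begin{itemize}
\item[(a)] Each $z_r$ has finite length at top levels and is $0.6$-reduced at all levels $k\succeq k^*$.
\item[(b)] Some $z_r$ has length greater than $1$ at some top level.
\item[(c)] Suppose $k^*$ is constant, $r$ is odd, and $z=z_r^{\pm1}$. Then for $i\neq j$ the Gromov product of $z^{(i)}$ and $z^{(j)}$ at $1$ is $O(1)$ at every top level.
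\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma \ref{Optimal} to each factor, conjugate, and make the base full. This gives $w=b_1c_1\cdots b_{2\ell}c_{2\ell}$, where the $c_r$ are constant and each $b_r$ is an element $pbq$ supplied by that lemma. Let $k^*$ be the largest scale of these $4\ell$ elements. It is infinite, because the $b_1^{(i)}$ are distinct and indiscernible.

Standard lifts satisfy (a) and (b). They also satisfy (c), unless $k^*$ is constant and $\nu(b_r)\sim k^*$ for some $r$. Assume that we are in this case, and let $z$ be the standard lift of one of $b_1,\ldots,b_{2\ell}$.

We claim that $(z^{(i)},z^{(j)})$ is $0.6$-reduced at every level $k\succeq k^*$. Only top levels need attention. Suppose $|\angle_u(z^{(i)},z^{(j)})|>0.6T_u$. Then both $|\angle_u(1,z^{(i)})|$ and $|\angle_u(1,z^{(j)})|$ exceed $R$. By Lemma \ref{Lift}(3), $u$ is algebraic over $Pa_i$ and over $Pa_j$, so it is constant. The finite numbers $\angle_u(1,z^{(i)})$, for $i\in\mathbb Q$, therefore all have the same type, and differ infinitesimally. This contradiction proves the claim.

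At a top level $k$, the Gromov products at $1$ of the pairs $z^{(i)},z^{(j)}$ also differ infinitesimally. So a single $p\in\Gamma^*$ is close to all three sides of every triangle $(1,z^{(i)},z^{(j)})$. By the claim and Corollary \ref{Persist}, the same $p$ has this property at all levels $\geq k$, with a uniform constant. By saturation some $p$ has it at all top levels. By Lemma \ref{Bases} we may take $p$ constant and the base full.

Now $z'=p^{-1}z$ is $0.52$-reduced at levels $k\succeq k^*$ by Corollary \ref{Persist}, and it has the property in (c). Repeat the argument with $z'^{-1}$ to obtain a constant $q$, and put $z''=z'q$. Then $z''$ is close to $[1,z']_k$ at every top level. So $z''$ is $0.53$-reduced at levels $k\succeq k^*$, and both $z''$ and its inverse have the property in (c).

Do this for each $b_r$, and absorb $\bar p$ and $\bar q^{-1}$ into the adjacent constants. These still have scale $\preceq k^*$, and we take their standard lifts. This gives (a) and (c). Finally, suppose $\nu(b_r)\sim k^*$. Since $k^*$ is constant, Lemma \ref{Optimal} and indiscernibility give $\nu(\bar p^{-1}b_r\bar q)\succeq k^*$. This gives (b).
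\end{proof}

We fix these data. The \emph{polygon} is the path with vertices $g_r=z_1\cdots z_r$, for $0\leq r\leq4\ell$. Note that $\bar g_{4\ell}=1$. Its \emph{sides} are the pairs $(g_{r-1},g_r)$, and we refer to a side by its label $z_r$. The \emph{kind} of a side $z$ is left, right or constant, and $B(z)$ denotes $B_0$, $B_1$ or $C$ accordingly. Left and right sides are called \emph{moving}.

Two distinct sides are \emph{neighbours} if, in the cyclic order, one of the two arcs strictly between them contains no moving side. Neighbours have different kinds, and a side has at most four neighbours. For neighbours $z,z'$, the endpoints $y$ of $z$ and $y'$ of $z'$ that bound this arc are their \emph{junction points}. The element $\ov{y^{-1}y'}$ is constant.

\subsection{Overlaps of sides}

\begin{lemma}\label{Sides}
Let $z,z'$ be labels of sides or their inverses, and let $f\in\Gamma^*$. Suppose that $(1,z)$ and $(f,fz')$ have overlap at least $R$ at a top level $k$.
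\begin{enumerate}
\item In $G_k$ we have $f=ee'^{-1}$, with $e$ of the kind of $z$ and $e'$ of the kind of $z'$.
\item If the two kinds differ, then $k$ is constant. Moreover we can choose $e,e'$ and constants $s,t\in\Gamma^*$ with $d_k(s,t)\geq R/2$ so that $es,et$ are close to $[1,z]_k$ and $e's,e't$ are close to $[1,z']_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $|z|_k$ and $|z'|_k$ are finite and at least $R$. So $\nu(z)\sim k\sim\nu(z')$, and $k$ is definable from each of $z$ and $z'$. In particular $k$ is constant if the kinds differ.

The geodesic $[1,z]_k$ is at Hausdorff distance $O(1)$ from a finite subset of $\Gamma^*$ whose elements have the kind of $z$, and likewise for $z'$. So we find $p,q$ in the first set and $p',q'$ in the second such that $d_k(p,q)\geq R-O(1)$, $p$ is close to $fp'$, and $q$ is close to $fq'$. By acylindricity, the class of $f$ in $G_k$ is algebraic over $k,p,q,p',q'$.

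This settles the case of equal kinds. It also settles the case where $z'$ is constant: take $(s,t)=(p',q')$ and $e'=1$. Up to symmetry, it remains to treat $z$ left and $z'$ right. The pair $(p',q')$ can be moved close to $(p,q)$, and the base is full. So there is a constant pair $(s,t)$ that can be moved close to $(p,q)$, and a left element $e$ does this. Then $f^{-1}e$ moves $(s,t)$ close to $(p',q')$. By acylindricity its class in $G_k$ has a right representative $e'$.
\end{proof}

\begin{lemma}\label{Chord}
Let $z,z'$ be distinct sides, with initial vertices $g,g'$.
\begin{enumerate}
\item If they are not neighbours, then $\ov{g^{-1}g'}\notin B(z)B(z')$.
\item Suppose they are neighbours with junction points $y,y'$, and let $f\in\Gamma^*$ be such that $\ov{y^{-1}fy}$ is constant. Then at every top level the side $z$ and the $f$-translate of the side $z'$ have overlap less than $R$.
\end{enumerate}
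\end{lemma}

\begin{proof}
(1) By symmetry assume that $z$ comes first. Then $w$ is conjugate to $\bar zA\bar z'A'$, where each of the subwords $A,A'$ contains a moving side. Suppose $\pi(\bar zA)=ee'$ with $e\in B(z)$ and $e'\in B(z')$. Then $w$ is a product of conjugates of
\[
(e^{-1}\bar z)\,A\,e'^{-1}\qquad\text{and}\qquad e\,(e'\bar z')\,A'.
\]
Both lie in $\ker\pi$. Constants can be absorbed into adjacent factors, so both have length less than $2\ell$. This contradicts $(\dagger)$.

(2) Suppose the overlap is at least $R$ at a top level $k$. Inverting labels if necessary, write the two sides as $(y,yz)$ and $(y',y'z')$. By Lemma \ref{Sides}, $k^*$ is constant and $y^{-1}fy'=ee'^{-1}$ in $G_k$, with $s,t$ as in that lemma. The left hand side has constant image in $B^*$. Hence $\bar e$ and $\bar e'$ lie in $B(z)\cap B(z')=C$.

One of the two sides is moving, say $z$. One of the points $es,et$, call it $p$, has $|p|_k\geq R/4$. It is close to $[1,z]_k$, so it has finite length at level $k$, and by Corollary \ref{Persist} it is $0.9$-reduced at all levels $\geq k$. As $\bar p$ is constant, Lemma \ref{Few} shows that the class of $p$ in $G_k$ is constant. By indiscernibility $p$ is close to every $[1,z^{(i)}]_k$. This contradicts Proposition \ref{Normal}(c).
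\end{proof}

\subsection{Overlaps of paths}

By a \emph{path} we mean a nonempty subpath $\gamma$ of $g_0,\ldots,g_{4\ell}$, and $|\gamma|$ is its number of sides. Rises and overlaps of paths are those of their pairs of endpoints. A path is \emph{clean} if every pair of its vertices is reduced at every top level. Single sides are clean.

The next proposition is the key to the proof. An element that makes two clean paths overlap is a word in left and right elements, and the length of this word is controlled by one of the paths alone.

\begin{proposition}\label{Paths}
Let $\gamma,\gamma'$ be clean paths and let $f\in\Gamma^*$. Suppose that $\gamma$ and $f\gamma'$ have overlap at least $R$ at a top level. Then there are sides $z$ of $\gamma$ and $z'$ of $\gamma'$, with initial vertices $g$ and $g'$, such that $\ov{g^{-1}fg'}$ is the image under $\pi$ of an element of length at most $12|\gamma'|-10$. If $|\gamma'|=1$, then moreover $\ov{g^{-1}fg'}\in B(z)B(z')$.
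\end{proposition}

\begin{proof}
We use induction on $|\gamma|+|\gamma'|$, for all top levels at once. If both paths are single sides, apply Lemma \ref{Sides}(1).

Otherwise apply Lemma \ref{Down} to $\gamma$ and $f\gamma'$, and conjugate the resulting power by $f$. One level down, $\gamma$ and $cft\gamma'$ have overlap at least $100R$, where $\bar c=1$. Either $t=1$, or $t$ is a power of a root $u$ with $\|t\|\leq200R$ and $|\angle_u(\gamma')|\geq1000R$.

Put $s=|\gamma'|$. Cut $\gamma$ into at most four paths with at most $\lceil|\gamma|/4\rceil$ sides each, and cut $\gamma'$ in the same way. By additivity, some part of $\gamma$ has overlap at least $R$ with the $cft$-translate of some part of $\gamma'$. The induction hypothesis applies to this pair, and expresses $\ov{g^{-1}ftg'}$ for suitable $g,g'$. If $t=1$ we are done.

Otherwise some part $\gamma''$ of $\gamma'$ has $|\angle_u(\gamma'')|\geq250R$. It has overlap at least $R$ with $t\gamma''$. Since $2|\gamma''|<|\gamma|+s$, the induction hypothesis expresses $\ov{h^{-1}th'}$ for two vertices $h,h'$ of $\gamma''$. Now
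\[
g^{-1}fg'=(g^{-1}ftg')\,(g'^{-1}h')\,(h^{-1}th')^{-1}\,(h^{-1}g').
\]
If $s=1$, then $h=h'=g'$ and the image of this product lies in $B(z)B(z')$. If $s\geq2$, we obtain an expression of length at most
\[
2\big(12\lceil s/4\rceil-10\big)+2s\leq8s-2\leq12s-10.\qedhere
\]
\end{proof}

\section{Main proof}\label{Proof}

We keep the counterexample $w$ and its polygon, and show first that the whole polygon is clean.

Suppose it is not, and let $\gamma$ be a path that is not clean and has as few sides as possible. All its proper subpaths are clean. So there is a root $u$, at a top level, with
\[
\angle_u(\gamma)>(1-\eps)T,\qquad T=T_u.
\]
In the next two subsections, rises refer to $u$ and overlaps to its level. We will use the following observation. If two paths have rises of absolute value at least $10R$, then the first has overlap at least $R$ with a translate of the second by a finite power of $u$. Each of them also has overlap at least $R$ with its own $u$-translate.

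\subsection{Long side case}

Suppose that some side $z$ of $\gamma$, with initial vertex $g$, has $|\angle_u(z)|>10R$. Proposition \ref{Paths}, applied to this side and its $u$-translate, gives $\ov{g^{-1}ug}\in B(z)$. The same then holds at the other endpoint of $z$.

Removing $z$ and its neighbours from $\gamma$ leaves at most two paths, and they are clean. Suppose one of them has rise of absolute value at least $10R$. Proposition \ref{Paths} gives a side $z'$ of it, with initial vertex $g'$, and an integer $j$ such that $\ov{g'^{-1}u^jg}\in B(z')B(z)$. Then $\ov{g'^{-1}g}\in B(z')B(z)$, contrary to Lemma \ref{Chord}(1).

So the neighbours of $z$ in $\gamma$ have total rise at least $(1-\eps)T-0.6T-20R$. One of them, $z'$, has rise greater than $10R$. Let $y,y'$ be the junction points. As above, $\ov{y^{-1}uy}\in B(z)$ and $\ov{y'^{-1}uy'}\in B(z')$. These two elements are conjugate by a constant, so they lie in $B(z)\cap B(z')=C$. But the side $z$ has overlap at least $R$ with a translate of the side $z'$ by a power of $u$. This contradicts Lemma \ref{Chord}(2).

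\subsection{Short sides case}

Suppose now that every side of $\gamma$ has rise of absolute value at most $10R$. Starting from the beginning of $\gamma$, cut off successive paths $\gamma_1,\ldots,\gamma_M$, each as short as possible subject to having rise at least $10R$, for as long as this can be done. Each has rise at most $20R$, and what is left has rise less than $10R$. Proper subpaths of $\gamma$ are clean, so the total rise of $\gamma_1\cdots\gamma_M$ is within $10R$ of $(1-\eps)T$. In particular
\[
M\geq\frac{T}{30R}\geq\frac{n\tau}{30R}.
\]

Let $\gamma_*$ be one of the $\gamma_r$ with the fewest sides. Let $\omega=|\gamma_*|$, and let $g_*$ be its initial vertex. Proposition \ref{Paths}, applied to $\gamma_*$ and $u\gamma_*$, gives $U\in H_P$ with
\[
\pi(U)=\ov{g_*^{-1}ug_*},\qquad|U|\leq14\omega.
\]
For each $r$ choose an integer $j_r$ such that the height of $u^{j_r}g_*$ is within $O(1)$ of that of the initial vertex of $\gamma_r$. Apply Proposition \ref{Paths} to $\gamma_r$ and $u^{j_r}\gamma_*$. We obtain a vertex $p_r$ of $\gamma_r$ and $E_r\in H_P$ with
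\[
\bar p_r=\ov{u^{j_r}g_*}\,\pi(E_r),\qquad|E_r|\leq13\omega.
\]
Let $Z_r\in H_P$ be the subword of $w$ read from $p_r$ to $p_{r+1}$. Then
\begin{equation}\label{Step}
Z_r^{-1}\,E_r^{-1}\,U^{j_{r+1}-j_r}\,E_{r+1}\in\ker\pi.
\end{equation}

Any arc of the polygon, read cyclically, that contains $M-2$ of the paths $\gamma_r$ has at least $((M-2)\omega-1)/2\geq M\omega/3$ moving sides. This applies to the complement of $Z_r$. Since $|j_{r+1}-j_r|\leq21R/\tau$, the element \eqref{Step} has length at most
\[
2\ell-M\omega/3+1+(26+300R/\tau)\,\omega,
\]
which is less than $2\ell$ by the choice of $n$. By $(\dagger)$ it is formal. The element $U^n$ is formal too. So, with $j=j_M-j_1$, we have
\[
Z_1\cdots Z_{M-1}\equiv E_1^{-1}U^{j-n}E_M
\]
modulo formal elements.

The left hand side is a subword of $w$ with at least $M\omega/3\geq n\tau\omega/(90R)$ moving sides. On the other hand $|j\|u\|-T|\leq\eps T+31R$, so $|j-n|\leq\eps n+31R/\tau$. The right hand side therefore has length at most
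\[
26\omega+14\omega\,(\eps n+31R/\tau)\leq15\eps n\omega<\frac{n\tau\omega}{90R}-2.
\]
Substituting it in $w$ yields an element of $\ker\pi$ that is shorter than $w$ and congruent to $w$ modulo formal elements. This contradicts $(\dagger)$.

\subsection{Conclusion}

\begin{theorem}\label{Formal}
For every indiscernible sequence in $\M$ and every base, all elements of $\ker\pi$ are formal.
\end{theorem}

\begin{proof}
Otherwise we have the polygon of Section \ref{Poly}, and we have just shown that it is clean. Its last vertex $g_{4\ell}$ is trivial in $B^*$ and has finite length at top levels. By Lemma \ref{Lift}(2), it lies in $N_k$ for some top level $k$. It is reduced at level $k-1$, so the Greendlinger lemma gives $g_{4\ell}\in N_{k-1}$. Continuing in this way, the polygon is closed at every top level.

By Proposition \ref{Normal}(b), some side $z$ has length greater than $1$ at some top level. Lengths grow by a factor of at least $1/\lambda$ at each step down. So $z$ has length at least $4\ell R$ at some top level. There the signed overlaps of $z$ with all $4\ell$ sides add up to zero, and its signed overlap with itself is its length. Hence $z$ has overlap at least $R$ with another side $z'$. By Lemmas \ref{Sides}(1) and \ref{Chord}(1), $z$ and $z'$ are neighbours. This contradicts Lemma \ref{Chord}(2) with $f=1$.
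\end{proof}

\begin{proof}[Proof of Theorem \ref{Twin}]
By Ramsey's theorem and compactness, $\M$ contains an indiscernible sequence with the same type in the language of groups as the given one. By saturation it suffices to find small subgroups as required for this sequence.

Unions of chains of bases are bases. So by Theorem \ref{Formal}, each base $P$ lies in a base $P'$ such that the kernel of $\pi$ on $H_P$ is mapped into $H_{P'}^n$. Iterate this countably many times and let $Q$ be the union. Then the kernel of $\pi$ on $H_Q$ is $H_Q^n$. The isomorphism $B_1\to B_0$ is $f(a_1)\mapsto f(a_0)$, for $f$ definable over $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We show that for every word $w(x,y)$ the formula $w(x,y)=1$ is equational in $B$. If it is not, there is an indiscernible sequence $a_i=(b_i,c_i)$ in an elementary extension with $w(c_1,b_0)=1$ and $w(c_0,b_0)\neq1$. By Theorem \ref{Twin}, the identity of $B_0$ and the isomorphism $B_1\to B_0$ extend to a morphism $\langle B_0,B_1\rangle\to B_0$. It sends $w(c_1,b_0)$ to $w(c_0,b_0)$, a contradiction.

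The equations in $m$ unknowns with at most $\ell$ occurrences of unknowns are instances of finitely many such formulas, which gives (1). Quantifier-free formulas are Boolean combinations of such formulas, which gives (2). The exponent was fixed in Section \ref{Hyp} in terms of $\Gamma$ alone.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
For (1), take $F_2/F_2^p$. It is infinite and its abelian subgroups are cyclic \cite{Adi}.

For (2), suppose $K\subseteq B^m$ is such a field. Use the given words to define the three operations on all of $B^m$. Consider the equations
\[
(x-y)\cdot(x-y)^{-1}=1_K,\qquad 0_K\cdot(x-y)^{-1}=0_K
\]
in the tuple $x$, with $y$ ranging over $K$. By Theorem \ref{Main}, finitely many values of $y$ give an equivalent system. Any $x\in K$ other than these values satisfies that system, and hence also the two equations with $y=x$. This gives $1_K=0_K$, a contradiction.
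\end{proof}

\begin{thebibliography}{99}

\bibitem{Adi} S.~I. Adian, \emph{The Burnside problem and identities in groups}, Ergebnisse der Mathematik 95, Springer, 1979.

\bibitem{BL} Ch.~Berline and D.~Lascar, \emph{Superstable groups}, Ann. Pure Appl. Logic 30 (1986).

\bibitem{BS} A.~Byron and R.~Sklinos, \emph{Fields definable in the free group}, arXiv:1512.07922.

\bibitem{Che} G.~Cherlin, \emph{Groups of small Morley rank}, Ann. Math. Logic 17 (1979).

\bibitem{Cou14} R.~Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. 24 (2014). Numbering as in arXiv:1302.6933.

\bibitem{Cou18} R.~Coulon, \emph{Detecting trivial elements of periodic quotients}, Bull. Soc. Math. France 146 (2018). Numbering as in arXiv:1211.4267.

\bibitem{CSe} R.~Coulon and Z.~Sela, \emph{Equations in Burnside groups}, arXiv:2112.07409.

\bibitem{CSt} R.~Coulon and M.~Steenbock, \emph{Product set growth in Burnside groups}, J. \'Ec. polytech. Math. 9 (2022). Numbering as in arXiv:2102.10885.

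\bibitem{DG} T.~Delzant and M.~Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. 1 (2008).

\bibitem{IO} S.~V. Ivanov and A.~Yu. Ol'shanskii, \emph{On finite and locally finite subgroups of free Burnside groups of large even exponents}, J. Algebra 195 (1997).

\bibitem{KR} I.~Kapovich and K.~Rafi, \emph{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. 8 (2014).

\bibitem{KM} O.~Kharlampovich and A.~Myasnikov, \emph{Elementary theory of free non-abelian groups}, J. Algebra 302 (2006).

\bibitem{PS} A.~Pillay and G.~Srour, \emph{Closed sets and chain conditions in stable theories}, J. Symbolic Logic 49 (1984).

\bibitem{Sel6} Z.~Sela, \emph{Diophantine geometry over groups VI: the elementary theory of a free group}, Geom. Funct. Anal. 16 (2006).

\bibitem{Sel8} Z.~Sela, \emph{Diophantine geometry over groups VIII: stability}, Ann. of Math. 177 (2013).

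\end{thebibliography}

\end{document}
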